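\documentclass[a4paper,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Question}
\newdefinition{ex}[thm]{Example}
\newdefinition{rem}[thm]{Remark}
\newdefinition{q}{Question}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\begin{frontmatter}
\title{Coordinate crosses and actions of $(\Z/p)^n$ on affine $n$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of P. Russell: a smooth contractible complex affine
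variety of dimension $n$ which contains the coordinate cross
$x_1\cdots x_n=0$ as a closed subvariety is isomorphic to $\A^n$.
The same method shows that every faithful action of $(\Z/p)^n$ on $\A^n$
is linearizable, over any field in which the prime $p$ is invertible.
We extend this to affine fibrations over normal domains and, in
characteristic zero, to all finite groups containing $(\Z/p)^n$.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec_intro}

We write $R^{[n]}$ for a polynomial ring in $n$ variables over a ring $R$.
The \emph{coordinate cross} $\K_n\subset\A^n$ is the hypersurface
$x_1\cdots x_n=0$. One of the basic problems of affine algebraic geometry is
to recognize $\A^n$ among the varieties that have its topology. P. Russell
conjectured that the following question has a positive answer
(see \cite{Jel10}, Introduction).

\begin{q}\label{q_1}
Let $X$ be a smooth contractible affine variety of dimension $n$ over $\C$
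which admits a closed embedding $\K_n\to X$. Is $X$ isomorphic to $\A^n$?
\end{q}

Positive answers have been obtained under extra hypotheses, namely when
\begin{enumerate}
\item[(1)] $n=2$ (by the theory of lines on acyclic surfaces, see \cite{Zai});
\item[(2)] $X$ is dominated by $\A^n$ (Z. Jelonek, \cite{Jel97});
\item[(3)] $X$ is covered by polynomial curves (Z. Jelonek, \cite{Jel10}).
\end{enumerate}
As far as we know, the general case has remained open. We settle it in a form
which is valid in every characteristic, and in which only one cohomology
group has to vanish (see Theorem \ref{Th_Russell}).

\medskip
\noindent
{\bf Theorem A.} Let $X$ be a smooth factorial affine variety of dimension $n$
over an algebraically closed field $k$. Suppose that
$H^n_{\text{\'et}}(X,\Z/p)=0$ for one prime $p$ invertible in $k$. Then every
closed embedding $\K_n\to X$ extends to an isomorphism $\A^n\to X$.
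In particular, Russell's conjecture is true.

\medskip

A cross also occurs as the union of the mirrors of $n$ commuting reflections.
This links Question \ref{q_1} to the linearization problem for finite groups.

\begin{q}\label{q_2}
Let $k$ be a field and $G$ a finite subgroup of $\Aut_k(k^{[n]})$ whose order
is invertible in $k$. Does $G$ act linearly on some system of variables?
\end{q}

The answer is yes for $n\le 2$ (see \cite{Kam}). It is no in general, already
for $S_3$ acting on $\C^4$ \cite{FM}. The recent counterexample to
cancellation \cite{OAI} gives non-linearizable actions of cyclic groups on
$\C^5$. The positive results in higher dimension mostly concern infinite
groups. Bia{\l}ynicki-Birula \cite{BB} linearized tori of dimension $n$ and
$n-1$, and Popov \cite{Pop} extended this to disconnected groups. Kraft and
Russell \cite{KR} linearized the faithful actions of infinite reductive groups
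on $\C^3$, and those of finite groups on $\C^3$ which fix a variable. For
$p$-groups, Smith theory gives information on the fixed locus
(\cite{PR}, \cite{Ser}). For large $p$, Xu \cite{Xu} proved that a rationally
connected $n$-fold with a faithful action of $(\Z/p)^n$ is rational. We know
of no earlier theorem which, for some $n\ge3$, linearizes all faithful actions
on $\A^n$ of a given non-trivial finite subgroup of $GL_n$.

We prove such a theorem in every dimension. It is a finite counterpart of
Bia{\l}ynicki-Birula's theorem on $n$-dimensional tori (see Theorems
\ref{Th_field} and \ref{Th_over}).

\medskip
\noindent
{\bf Theorem B.} Let $k$ be a field, $p$ a prime invertible in $k$, and
$G\cong(\Z/p)^n$ a subgroup of $\Aut_k(k^{[n]})$. Then $G$ acts diagonally on
some system of variables. If $k$ has characteristic $0$, then every finite
subgroup of $\Aut_k(k^{[n]})$ containing $G$ acts linearly on these variables.

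\medskip

For example, every faithful action of $(\Z/2)^3$ or of $\Z/2\times A_5$ on
$\C^3$, and of the Weyl group of $E_8$ on $\C^8$, is linearizable. The theorem
says nothing about cyclic groups acting on $\C^3$.

Our starting point is the argument of Wright \cite{Wri} for planes
$bZ^m-a$, as developed by Das and Dutta \cite{DD}. Multiplying $Z$ by a root
of unity defines a reflection of the plane, and the equation of its mirror
turns out to be a variable. Das and Dutta then pass to a discrete valuation
ring (DVR) by testing this variable on the fibres. We keep both steps. The
first is tied to dimension two by its use of the Jung--van der Kulk theorem,
which we replace by a cohomological criterion for $n$ functions to be
variables (Theorem \ref{Th_crit}). The criterion does not require the mirrors
to be affine spaces. This is essential, since Smith theory only shows that
they are acyclic modulo $p$. The second step then gives the following result
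(see Theorem \ref{Th_ring}).

\medskip
\noindent
{\bf Theorem C.} Let $R$ be a Noetherian normal domain in which $p$ is
invertible, and $B$ an $\A^n$-fibration over $R$ such that $\Aut_R(B)$ has a
subgroup $G\cong(\Z/p)^n$. Then $B$ is the symmetric algebra of a direct sum of
$n$ invertible $R$-modules, on each of which $G$ acts by a character.
In particular, $B=R^{[n]}$ if $R$ is a DVR.

\medskip

Section \ref{sec_prelim} collects the results that we quote. Section
\ref{sec_cross} contains the criterion and Theorem A. Sections
\ref{sec_field} and \ref{sec_ring} treat actions of $(\Z/p)^n$ over a field and
over a normal domain, and section \ref{sec_over} treats larger finite groups.

\section{Preliminaries}\label{sec_prelim}

Rings are commutative, $n\ge1$, and $p$ is a prime which is invertible in the
ground ring. Varieties are irreducible and are taken over algebraically closed
fields. An \emph{$\A^n$-fibration} over $R$ is a finitely generated flat
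$R$-algebra whose fibre at each prime $P$ is $k(P)^{[n]}$, where $k(P)$ is the
residue field. We put $[n]=\{1,\dots,n\}$.

Cohomology is \'etale cohomology. Over $\C$ and with finite coefficients, it
agrees with singular cohomology. For a scheme $Y$ of finite type over an
algebraically closed field $k$, set $b_i(Y)=\dim H^i(Y,\Z/p)$. We call $Y$
\emph{$p$-acyclic} if $b_0(Y)=1$ and $b_i(Y)=0$ for $i>0$. Affine spaces are
$p$-acyclic.

Let $\Lambda=\Z/p^N$. We fix a compatible system of $p$-power roots of unity in
$k$ and use it to identify $\Lambda$ with $\mu_{p^N}$. Units $u_1,\dots,u_r$ on
a $k$-scheme $Y$ have Kummer classes in $H^1(Y,\Lambda)$. Their cup product is
the \emph{symbol} $\{u_1,\dots,u_r\}\in H^r(Y,\Lambda)$, the empty symbol being
$1\in\Lambda$. Symbols are compatible with pull-back and with reduction of the
coefficients.

In the next three statements $k$ is algebraically closed. Our main tool is
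Artin's vanishing theorem (\cite{SGA4}, XIV, 3.1 and 3.2; for
constructibility see \cite{SGA45}, Th. finitude, 1.1).

\begin{thm}\label{Artin}
Let $Z$ be an affine scheme of finite type over $k$.
\begin{enumerate}
\item[(1)] If a sheaf $\mathcal F$ of $\Lambda$-modules on $Z$ vanishes outside
a closed subset of dimension at most $d$, then $H^i(Z,\mathcal F)=0$ for $i>d$.
\item[(2)] If $j:V\to Z$ is the inclusion of an affine open subset of dimension
$n$, then $R^bj_*\Lambda$ is constructible and vanishes outside a closed subset
of dimension at most $n-b$.
\end{enumerate}
\end{thm}

We need one piece of the Gysin sequence (\cite{Mil}, VI.5).

\begin{thm}\label{Gysin}
Let $Y$ be a smooth $k$-scheme and $S\subset Y$ a smooth closed subscheme of
pure codimension one. Then $b_r(Y\setminus S)\le b_r(Y)+b_{r-1}(S)$.
\end{thm}

Let $v$ be a discrete valuation, trivial on $k$, of a field $K\supset k$, and
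let $\kappa$ be its residue field. There is a residue homomorphism
$\partial_v:H^r(K,\Lambda)\to H^{r-1}(\kappa,\Lambda)$ such that
\begin{equation}\label{eq_res}
\partial_v\{a,u_2,\dots,u_r\}=\pm\, v(a)\{\bar u_2,\dots,\bar u_r\}
\end{equation}
whenever $a\in K^*$ and $v(u_i)=0$ for all $i$ (\cite{GS}, Chapters 6 and 7).
It has the following standard consequence.

\begin{lem}\label{Lem_symbol}
Let $\Oh$ be a regular local $k$-algebra with field of fractions $K$ and
regular system of parameters $t_1,\dots,t_r$. Then $\{t_1,\dots,t_r\}$ has order
$p^N$ in $H^r(K,\Lambda)$. It remains non-zero over every extension $L$ of $K$
with $[L:K]<p^N$.
\end{lem}

\begin{proof}
The residue along $t_1=0$ is, up to sign, the corresponding symbol for the
regular local ring $\Oh/(t_1)$. After $r$ such steps we reach $\pm1\in\Lambda$,
which proves the first claim. By corestriction, the kernel of
$H^r(K,\Lambda)\to H^r(L,\Lambda)$ is killed by $[L:K]$. The second claim
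follows.
\end{proof}

Let a finite group $H$ act on an $R$-algebra $B$, and put $X=\Spec B$. The
\emph{fixed scheme} $X^H$ is defined by the ideal $\fa_H$ generated by all
elements $h(b)-b$. Its formation commutes with base change. If $H$ is generated
by subgroups $H_i$, then $\fa_H=\sum_i\fa_{H_i}$. The next result can be found
in (\cite{Edi}, section 3).

\begin{thm}\label{Fixed}
If $X$ is smooth over $R$ and $|H|$ is invertible in $R$, then $X^H$ is smooth
over $R$. If $R$ is an algebraically closed field and $y\in X^H$ is a closed
point, then $T_y(X^H)=(T_yX)^H$.
\end{thm}

Apply this to the kernel of the representation of $H$ on $T_yX$. It shows that
if $X$ is a smooth variety on which such a group $H$ acts faithfully, then $H$
acts faithfully on $T_yX$.

We use Smith's theorem in the form given by Serre (\cite{Ser}, Theorem 7.5 and
its Corollary).

\begin{thm}\label{Smith}
Let a finite $p$-group $H$ act on a $p$-acyclic quasi-projective variety $Y$.
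Then $Y^H$ is $p$-acyclic. In particular, it is non-empty and connected.
\end{thm}

The last result is needed only in section \ref{sec_over}. It is part of the
Shephard--Todd classification (\cite{ST}; see also the tables in \cite{LT}).
A \emph{reflection} is a linear map of finite order whose fixed space, its
\emph{mirror}, is a hyperplane.

\begin{thm}\label{ShTo}
An irreducible finite subgroup of $GL_r(\C)$ generated by reflections is
conjugate to one of the following.
\begin{enumerate}
\item[(1)] The symmetric group $S_{r+1}$ in its standard representation.
\item[(2)] A monomial group $G(m,e,r)$ with $m,r\ge2$. It contains all diagonal
matrices of determinant $1$ whose diagonal entries are $m$th roots of unity.
\item[(3)] The Weyl group of $E_6$.
\item[(4)] A group which contains a scalar matrix other than the identity.
\end{enumerate}
\end{thm}

\section{Coordinate crosses}\label{sec_cross}

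In this section $k$ is algebraically closed. We begin with two lemmas which
produce cohomology classes. From them we deduce a criterion for variables
(Theorem \ref{Th_crit}), a version of it for hypersurfaces with normal
crossings (Theorem \ref{Th_strata}), and Theorem A. The use of Artin's theorem
for maps to a torus was suggested by the work of Gabber--Loeser \cite{GL} and
Liu--Maxim--Wang \cite{LMW}, although their results are not needed.

\begin{lem}\label{Lem_interp}
Let $Z$ be an affine variety of dimension $n$, let $0\ne f\in\Oh(Z)$, and let
$V$ be the open set $f\ne0$. Let $z_1,\dots,z_m$ be distinct closed points of
$Z$, with henselized local rings $\Oh^h_{z_i}$. Then the restriction map
\[
H^n(V,\Lambda)\longrightarrow\bigoplus_{i=1}^m
H^n\bigl(\Spec\Oh^h_{z_i}[1/f],\Lambda\bigr)
\]
is surjective.
\end{lem}

\begin{proof}
Let $j:V\to Z$ be the inclusion. By Theorem \ref{Artin}, the terms
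$E_2^{a,b}=H^a(Z,R^bj_*\Lambda)$ of the Leray spectral sequence vanish for
$a+b>n$. All differentials leaving position $(0,n)$ land in total degree $n+1$,
so they are zero. Hence $H^n(V,\Lambda)\to H^0(Z,R^nj_*\Lambda)$ is onto.
By Theorem \ref{Artin}(2), the sheaf $R^nj_*\Lambda$ is supported on finitely
many closed points. Its group of sections is therefore the direct sum of its
stalks at closed points. The stalk at $z_i$ is the $i$th summand in the
statement.
\end{proof}

\begin{lem}\label{Lem_extend}
Let $E$ be a closed subscheme of a scheme $U$. Let
$\alpha\in H^a(U\setminus E,\Lambda)$, and let $\eta\in H^b(U,\Lambda)$ restrict
to zero on $E$. Then $\alpha\cup\eta\in H^{a+b}(U\setminus E,\Lambda)$ is the
restriction of a class on $U$.
\end{lem}

\begin{proof}
Let $j$ and $i$ be the inclusions of $U\setminus E$ and $E$. The exact sequence
$0\to j_!\Lambda\to\Lambda\to i_*\Lambda\to0$ shows that $\eta$ lifts to
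$\tilde\eta\in H^b(U,j_!\Lambda)$. Regard cohomology classes as morphisms in the
derived category. The composite
\[
\Lambda\xrightarrow{\ \tilde\eta\ }j_!\Lambda[b]
\xrightarrow{\ j_!(\alpha)[b]\ }j_!\Lambda[a+b]\longrightarrow\Lambda[a+b]
\]
is a class on $U$ whose restriction to $U\setminus E$ is $\pm\,\alpha\cup\eta$.
\end{proof}

\begin{thm}\label{Th_crit}
Let $X=\Spec B$ be a normal affine variety of dimension $n$, let
$f_1,\dots,f_n\in B$, and put $f=f_1\cdots f_n$ and $U=\Spec B[1/f]$.
Suppose that
\begin{enumerate}
\item[(1)] $f_1,\dots,f_n$ generate the maximal ideal of $\Oh_{X,o}$ for some
closed point $o\in X$, and
\item[(2)] $b_n(U)\le1$.
\end{enumerate}
Then $B=k[f_1,\dots,f_n]$.
\end{thm}

\begin{proof}
By (1), the ring $\Oh_{X,o}$ is regular and the map
$F=(f_1,\dots,f_n):X\to\A^n$ is \'etale at $o$. Thus $A:=k[f_1,\dots,f_n]$ is a
polynomial ring. Let $K\subseteq L$ be the fields of fractions of $A\subseteq B$,
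and let $d=[L:K]$. Put $\theta=\{f_1,\dots,f_n\}$.

\smallskip
\noindent\underline{Step 1}: \ For every $N$, the class $\theta$ generates
$H^n(U,\Z/p^N)$.

For $N=1$ this follows from (2), because $\theta\ne0$ by Lemma \ref{Lem_symbol}
applied to $\Oh_{X,o}$. For $N>1$ we use induction and the exact sequence
\[
H^n(U,\Z/p^{N-1})\longrightarrow H^n(U,\Z/p^N)\longrightarrow H^n(U,\Z/p).
\]
The two outer groups are generated by $\theta$. The first map sends $\theta$ to
$p\theta$, and the second sends $\theta$ to $\theta$. So $\theta$ generates the
middle group.

\smallskip
\noindent\underline{Step 2}: \ $d=1$.

Let $\tilde A$ be the integral closure of $A$ in $L$. It is finite over $A$, and
$\tilde A\subseteq B$ since $B$ is normal. Put $Z=\Spec\tilde A$ and
$V=\Spec\tilde A[1/f]$, so that there is a birational morphism $U\to V$.

Let $A^h$ be the henselization of $A$ at the origin and $K^h$ its field of
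fractions. We have $\tilde A\otimes_AA^h=\prod_z\Oh_z^h$, where $z$ runs over
the points of $Z$ above the origin. Each $\Oh^h_z$ is a normal domain, finite
and torsion-free over $A^h$. Let $L_z$ be its field of fractions. Then
\[
L\otimes_KK^h=\prod_zL_z,\qquad d=\sum_z\,[L_z:K^h].
\]
Let $z_0$ be the image of $o$ in $Z$. The composite
$A^h\to\Oh^h_{z_0}\to\Oh^h_{X,o}$ is an isomorphism. So the second map is a
surjection between domains of dimension $n$, and hence an isomorphism.
Therefore $L_{z_0}=K^h$.

Suppose that $d>1$. Then there is a point $z_1\ne z_0$ above the origin. Choose
$N$ with $p^N>d$. By Lemma \ref{Lem_interp}, there is a class
$\xi\in H^n(V,\Lambda)$ which restricts to $0$ over $L_{z_0}$ and to $\theta$
over $L_{z_1}$. By Step 1, its pull-back to $U$ is $c\theta$ for some
$c\in\Lambda$. Hence $\xi=c\theta$ over $L$, and so over each $L_z$.

Over $L_{z_0}=K^h$ we get $c\theta=0$. Lemma \ref{Lem_symbol}, applied to $A^h$,
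gives $c=0$. Over $L_{z_1}$ we then get $\theta=0$. This contradicts the same
lemma, as $[L_{z_1}:K^h]<p^N$. Thus $L=K$.

\smallskip
\noindent\underline{Step 3}: \ For each prime element $g$ of $A$, some prime
ideal of $B$ lies over $gA$.

Suppose that this fails for $g$. Since $F$ is \'etale at $o$, its image contains
an open neighbourhood of the origin. So $g$ does not vanish at the origin. In
particular $g$ divides no $f_i$, and $D:=\Spec A[1/f]/(g)$ is an affine variety
of dimension $n-1$. After renumbering, the images of $f_2,\dots,f_n$ form a
transcendence basis of its function field $k(D)$. Choose $N$ with
$p^N>[k(D):k(f_2,\dots,f_n)]$. Lemma \ref{Lem_symbol}, applied to the local ring
of $k[f_2,\dots,f_n]$ at the origin, shows that
\begin{equation}\label{eq_nonzero}
\{f_2,\dots,f_n\}\ne0\quad\text{in }H^{n-1}(k(D),\Lambda).
\end{equation}

Let $E\subset U$ be the zero set of $g$, with its reduced structure. The image
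$F(E)$ is a constructible subset of $D$ which misses the generic point. So it
lies in a closed subset $D'$ of $D$ of dimension at most $n-2$ (empty if $n=1$).
As $D'$ is affine, Theorem \ref{Artin}(1) shows that $\{f_2,\dots,f_n\}$ is zero
on $D'$. It is therefore zero on $E$. By Lemma \ref{Lem_extend}, the class
$\{g,f_2,\dots,f_n\}$ on $U\setminus E$ extends to $U$. Steps 1 and 2 now give
\[
\{g,f_2,\dots,f_n\}=c\,\{f_1,\dots,f_n\}\quad\text{in }H^n(K,\Lambda)
\]
for some $c\in\Lambda$. Take residues at the $g$-adic valuation of $K$. By
\eqref{eq_res}, the right side has residue zero. By \eqref{eq_res} and
\eqref{eq_nonzero}, the left side has non-zero residue. This contradiction
proves Step 3.

\smallskip
Finally, let $g$ be a prime element of $A$ and $Q$ a prime ideal of $B$ over
$gA$. The local ring $B_Q\subset K$ dominates the valuation ring $A_{gA}$ of
$K$, so the two rings are equal. Hence $B\subseteq\bigcap_gA_{gA}=A$.
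\end{proof}

\begin{thm}\label{Th_strata}
Let $X=\Spec B$ be a smooth affine variety of dimension $n$, and let
$f_1,\dots,f_n\in B$. For $I\subseteq[n]$ put $X_I=\Spec B/(f_i:i\in I)$, so
that $X_\emptyset=X$. Suppose that
\begin{enumerate}
\item[(1)] each $X_I$ is smooth of pure dimension $n-|I|$,
\item[(2)] $X_{[n]}$ is a single point, and
\item[(3)] $b_{n-|I|}(X_I)=0$ for every $I\ne[n]$.
\end{enumerate}
Then $B=k[f_1,\dots,f_n]$.
\end{thm}

\begin{proof}
For disjoint subsets $I,J$ of $[n]$, let $X_{I,J}$ be the open subset of $X_I$
on which $f_j\ne0$ for all $j\in J$. Put $\beta(I,J)=b_{n-|I|}(X_{I,J})$. If
$j\notin I\cup J$, then $X_{I\cup\{j\},J}$ is a smooth divisor in $X_{I,J}$ with
complement $X_{I,J\cup\{j\}}$. Theorem \ref{Gysin} gives
\[
\beta(I,J\cup\{j\})\le\beta(I,J)+\beta(I\cup\{j\},J).
\]
Repeating this, we obtain
$\beta(\emptyset,[n])\le\sum_I\beta(I,\emptyset)=1$, which is condition (2) of
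Theorem \ref{Th_crit}. Condition (1) of that theorem holds at the reduced point
$X_{[n]}$.
\end{proof}

We can now prove Theorem A.

\begin{thm}\label{Th_Russell}
Let $X=\Spec B$ be a smooth affine variety of dimension $n$ such that $B$ is a
UFD and $b_n(X)=0$. Then every closed embedding $\iota:\K_n\to X$ extends to an
isomorphism $\A^n\to X$. The hypotheses on $X$ hold if $k=\C$ and $X$ is smooth,
affine and contractible.
\end{thm}

\begin{proof}
Let $H_i\subset\K_n$ be the hyperplane $x_i=0$, and let $f_i$ generate the ideal
of the prime divisor $\iota(H_i)$. Since $\iota$ is a closed embedding, it
preserves scheme-theoretic intersections. Hence
$X_I\cong\bigcap_{i\in I}H_i=\A^{n-|I|}$ for non-empty $I$. By Theorem
\ref{Th_strata}, the map $F=(f_1,\dots,f_n):X\to\A^n$ is an isomorphism.

For $j\ne i$, the restriction of $f_i\circ\iota$ to $H_j$ generates the ideal of
$H_i\cap H_j$. So it equals $c_{ij}x_i$ with $c_{ij}\in k^*$. All these $H_j$
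contain the $x_i$-axis, so $c_{ij}$ does not depend on $j$. After rescaling
$f_i$, we have $f_i\circ\iota=x_i$ on $\K_n$. Thus $F^{-1}$ extends $\iota$.

Now let $X$ be contractible over $\C$. We need only check that $\Pic X=0$. Let
$\bar X$ be a smooth projective completion of $X$. Then $H^1(\bar X,\C)$ injects
into $H^1(X,\C)=0$. So $\Pic\bar X$ and its quotient $\Pic X$ are finitely
generated. For each prime $\ell$, the Kummer sequence embeds
$\Pic X/\ell\Pic X$ in $H^2(X,\Z/\ell)=0$. Hence $\Pic X=0$.
\end{proof}

The following examples over $\C$ show that neither hypothesis on $X$ can be
omitted.

\begin{ex}
(1) The complement of $x_1\cdots x_n=1$ in $\A^n$ is smooth and factorial, and
contains $\K_n$ as a closed subset. It has a non-constant unit, so it is not
$\A^n$.

(2) The complement $X$ of a smooth conic in $\mathbb P^2$ has the homotopy type
of the real projective plane. So $b_2(X)=0$ for odd $p$, and $X\not\cong\A^2$.
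Two tangent lines of the conic cut out a closed copy of $\K_2$ in $X$.
\end{ex}

\section{Actions of $(\Z/p)^n$ over a field}\label{sec_field}

In this section we prove the first part of Theorem B. The proof does not
require the algebra to be a polynomial ring to begin with, and this leads to
two corollaries. We first locate the mirrors.

\begin{lem}\label{Lem_mirrors}
Let $X$ be a smooth $p$-acyclic affine variety of dimension $n$ with a faithful
action of $G\cong(\Z/p)^n$. There is a decomposition
$G=G_1\times\dots\times G_n$ into subgroups of order $p$ with the following
property. For every $I\subseteq[n]$, the fixed scheme of
$G_I:=\prod_{i\in I}G_i$ is smooth and $p$-acyclic of dimension $n-|I|$.
\end{lem}

\begin{proof}
By Theorem \ref{Smith}, $G$ has a fixed point $o$. The representation $T_oX$ is
faithful and is a sum of $n$ characters. These characters generate the dual
group of $G$, so they form a basis of it over $\Z/p$. Let $G_1,\dots,G_n$ be the
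subgroups generated by the members of the dual basis. Then
$\dim(T_oX)^{G_I}=n-|I|$. By Theorems \ref{Fixed} and \ref{Smith}, the scheme
$X^{G_I}$ is smooth, $p$-acyclic and in particular connected. Its dimension is
that of its tangent space at $o$.
\end{proof}

\begin{thm}\label{Th_field}
Let $k$ be any field in which $p$ is invertible, with algebraic closure
$\bar k$. Let $B$ be a smooth $k$-algebra which is a UFD, and suppose that
$X=\Spec(B\otimes_k\bar k)$ is $p$-acyclic of dimension $n$. Let
$G\cong(\Z/p)^n$ be a subgroup of $\Aut_k(B)$. Then $k$ contains the $p$th roots
of unity, $B=k[f_1,\dots,f_n]$ for suitable $f_i$, and $G$ consists of all the
automorphisms
\[
(f_1,\dots,f_n)\mapsto(\epsilon_1f_1,\dots,\epsilon_nf_n),\qquad
\epsilon_1^p=\dots=\epsilon_n^p=1.
\]
\end{thm}

\begin{proof}
Take $G_1,\dots,G_n$ as in Lemma \ref{Lem_mirrors}. The ring $B/\fa_{G_i}$
becomes a domain of dimension $n-1$ over $\bar k$. So $\fa_{G_i}$ is a prime
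ideal of height one, and $\fa_{G_i}=f_iB$ for some $f_i\in B$. In the notation
of Theorem \ref{Th_strata}, we have $X_I=X^{G_I}$ as schemes. By Lemma
\ref{Lem_mirrors}, the hypotheses of that theorem are satisfied. Hence
$B\otimes_k\bar k=\bar k[f_1,\dots,f_n]$, and so $B=k[f_1,\dots,f_n]$.

As $G$ is abelian, it preserves each ideal $f_iB$. It therefore multiplies $f_i$
by elements of $B^*=k^*$. This embeds $G$ in $\mu_p(k)^n$. The latter group has
at most $p^n$ elements, so the embedding is onto.
\end{proof}

Taking $B=k^{[n]}$ gives the first part of Theorem B. The theorem also applies
to the coordinate ring of any smooth contractible complex affine variety, by
the proof of Theorem \ref{Th_Russell}. It has the following consequence for
cancellation and for forms of affine space.

\begin{cor}\label{Cor_cancel}
Let $B$ be a $k$-algebra such that either $B^{[m]}=k^{[n+m]}$ for some $m$, or
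$B\otimes_kk'=k'^{[n]}$ for some finite Galois extension $k'$ of $k$. If
$\Aut_k(B)$ contains $(\Z/p)^n$, then $B=k^{[n]}$.
\end{cor}

\begin{proof}
In both cases $B$ is smooth, and $\Spec(B\otimes_k\bar k)$ is $p$-acyclic of
dimension $n$. In the first case $B$ is a UFD because $B^{[m]}$ is. In the
second, $\Pic B=H^1(\mathrm{Gal}(k'/k),k'^*)=0$, so $B$ is again a UFD. Now apply
Theorem \ref{Th_field}.
\end{proof}

Next comes an epimorphism theorem in the spirit of \cite{Wri} and \cite{DD},
in arbitrary dimension and codimension.

\begin{cor}\label{Cor_epi}
Let $m\ge2$ be invertible in $k$. Let $J$ be an ideal of
$S=k[Y_1,\dots,Y_r,Z_1,\dots,Z_n]$ generated by elements of
$S_0=k[Y_1,\dots,Y_r,Z_1^m,\dots,Z_n^m]$. If $B=S/J$ is $k^{[n]}$, then $B$ is
generated by the images $z_i$ of the $Z_i$. Thus $J$ is generated by $r$
variables of the form $Y_j-h_j(Z_1,\dots,Z_n)$.
\end{cor}

\begin{proof}
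We may assume that $k=\bar k$. Choose a prime $p$ dividing $m$, and let
$G=\mu_p^n$ act on $B$ by scaling the $z_i$. The element $Z_i$ belongs to a basis
of the free $S_0$-module $S$, so $Z_i\in J$ would imply $1\in J$. Hence
$z_i\ne0$ for all $i$, and the action is faithful. The fixed scheme of the $i$th
factor of $G$ has ideal $z_iB$. It is non-empty by Theorem \ref{Smith}, so it is
a hypersurface. In the variables $f_j$ of Theorem \ref{Th_field}, a subgroup of
order $p$ which fixes a hypersurface moves just one $f_j$, and its fixed scheme
has ideal $f_jB$. So the $z_i$ agree with the $f_j$ up to order and non-zero
scalars.
\end{proof}

\begin{rem}
Some condition on the rank is needed in Theorem B. By \cite{OAI}, there is a
complex affine fourfold $Y\not\cong\A^4$ with $Y\times\A^1\cong\A^5$. For
$n\ge5$, the group $\mu_p^{n-4}$ acts on $Y\times\A^{n-4}\cong\A^n$ with fixed
locus $Y$, so this action is not linearizable. In positive characteristic,
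Gupta's threefolds \cite{Gup} give such actions of rank $n-3$ for $n\ge4$. The
theorem also fails in characteristic $p$, where $(\Z/p)^n$ acts on $\A^n$ by
translations.
\end{rem}

\section{Actions of $(\Z/p)^n$ over a normal domain}\label{sec_ring}

We now turn to Theorem C. As in \cite{DD}, the candidate variables are found
over the ring and then tested on each fibre. The first lemma supplies the
candidates.

\begin{lem}\label{Lem_ideal}
Let $R$ be a Noetherian normal domain with field of fractions $K$, and let $B$
be an $\A^n$-fibration over $R$. Let $\fa$ be an invertible ideal of $B$, and let
$f$ generate $\fa\otimes_RK$ in $B\otimes_RK$. Then $\fa=f\mathfrak bB$ for an
invertible fractional ideal $\mathfrak b$ of $R$.
\end{lem}

\begin{proof}
The algebra $B$ is smooth and faithfully flat over $R$, and it is a normal
domain. The divisor of $f^{-1}\fa$ involves only height one primes $Q$ of $B$
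with $P:=Q\cap R\ne0$. By flatness, such a $P$ has height one. The ring $B/PB$
is flat over $R/P$ and its generic fibre is a domain, so $PB$ is prime. Hence
$Q=PB$, and a uniformizer of $R_P$ is a uniformizer of $B_Q$.

It follows that $f^{-1}\fa$ has the same divisor as $\mathfrak bB$, for some
divisorial fractional ideal $\mathfrak b$ of $R$. By flatness,
$\mathfrak bB=\mathfrak b\otimes_RB$ is divisorial, so $f^{-1}\fa=\mathfrak bB$.
By faithful flatness, $\mathfrak b$ is invertible.
\end{proof}

\begin{thm}\label{Th_ring}
Let $R$ be a Noetherian normal domain in which $p$ is invertible, $B$ an
$\A^n$-fibration over $R$, and $G\cong(\Z/p)^n$ a subgroup of $\Aut_R(B)$. Then
$B=\Sym_R(M_1\oplus\dots\oplus M_n)$ for invertible $R$-submodules $M_i$ of $B$,
on each of which $G$ acts by a character. If $\Pic R=0$, then $B=R^{[n]}$ and
$G$ is diagonalizable.
\end{thm}

\begin{proof}
Let $K$ be the field of fractions of $R$, and put $X=\Spec B$. The group $G$ acts
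faithfully on $B\otimes_RK=K^{[n]}$. Take $G_i$ and $f_i\in B\otimes_RK$ as in the
proof of Theorem \ref{Th_field}.

Each $X^{G_I}$ is smooth over $R$ by Theorem \ref{Fixed}. Its irreducible
components dominate $\Spec R$, and its generic fibre has dimension $n-|I|$. So
it has relative dimension $n-|I|$ everywhere. Its geometric fibres are
$p$-acyclic by Theorem \ref{Smith}.

In particular, $X^{G_i}$ is a smooth relative divisor, so the ideal $\fa_{G_i}$
is invertible. By Lemma \ref{Lem_ideal}, $\fa_{G_i}=M_iB$, where
$M_i=f_i\mathfrak b_i\subset B$ is an invertible $R$-module. The group $G$
multiplies $f_i$ by roots of unity in $K$, and these lie in $R$. Thus it acts on
$M_i$ by a character.

It remains to show that $\Sym_R(M_1\oplus\dots\oplus M_n)\to B$ is an
isomorphism. We may assume that $R$ is local and that $M_i=Rf_i$. On each
geometric fibre of $X$, the functions $f_i$ with $i\in I$ cut out the fibre of
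$X^{G_I}$. By Theorem \ref{Th_strata}, the map $(f_1,\dots,f_n):X\to\A^n_R$ is an
isomorphism on every geometric fibre, and hence on every fibre. Both schemes
are flat and of finite presentation over $R$, so the map is an isomorphism
(\cite{EGA}, 17.9.5).
\end{proof}

\begin{rem}
Theorem \ref{Th_ring} shows that the Dolgachev--Weisfeiler conjecture \cite{VD}
on local triviality holds for fibrations with such a symmetry. Without the
symmetry it fails, both for $\A^2$-fibrations over a DVR of positive residue
characteristic \cite{Asa} and for $\A^3$-fibrations over $\C^{[1]}$ \cite{OAI}.
For $B=R^{[2]}$, diagonalization of all finite abelian groups was known when
$R$ is a PID containing a field with enough roots of unity (\cite{KR},
\cite{Kur}).
\end{rem}

\section{Finite groups containing $(\Z/p)^n$ in characteristic zero}
\label{sec_over}

This section completes the proof of Theorem B. We show that each conjugate of a
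coordinate hyperplane meets the coordinate subspaces in acyclic varieties, and
that this forces it to be a hyperplane. For $I\subseteq[n]$, let
$\A_I\subseteq\A^n$ be the subspace defined by $x_i=0$ for $i\in I$.

\begin{lem}\label{Lem_linear}
Let $f\in\C[x_1,\dots,x_n]$ and let $\ell$ be a prime. Suppose that, for every
$I\subseteq[n]$, the restriction of $f$ to $\A_I$ is constant or has a smooth
$\ell$-acyclic zero scheme. Then $\deg f\le1$.
\end{lem}

\begin{proof}
We use induction on $n$. If $n=1$ and $f$ is not constant, its zero scheme is
one reduced point, so $\deg f=1$. Let $n\ge2$. The restriction of $f$ to each
coordinate hyperplane has degree at most one. Hence
$f=\lambda+x_1\cdots x_nh$ with $\deg\lambda\le1$. Suppose that $h\ne0$, and let
$Y$ be the zero scheme of $f$.

If $\lambda=0$, then $Y$ is singular at the origin, contrary to the hypothesis.

If $\lambda$ is a non-zero constant, then every $x_i$ is a unit on the smooth
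variety $Y$. The group $\Oh(Y)^*/\C^*$ is free abelian of finite rank. It is
also $\ell$-divisible, because $H^1(Y,\Z/\ell)=0$. So it is trivial, and every
$x_i$ is constant on $Y$. This is impossible, as $\dim Y=n-1\ge1$.

In the remaining case we may assume that $x_n$ occurs in $\lambda$. Then $f$ is
non-constant on $\A_I$ for every $I\subseteq[n-1]$. So Theorem \ref{Th_strata},
with the prime $\ell$, applies to $x_1,\dots,x_{n-1},f$, and these polynomials
generate $\C[x_1,\dots,x_n]$. Therefore
$f\in\C^*x_n+\C[x_1,\dots,x_{n-1}]$, which contradicts $h\ne0$.
\end{proof}

\begin{lem}\label{Lem_elliptic}
Let $W$ be a complex vector space of dimension $r\ge1$, and let $H\subset GL(W)$
be an irreducible finite group generated by reflections. Suppose that $H$
contains $r-1$ commuting reflections with distinct mirrors. Then $H$ has a
subgroup $Q$ of prime power order with $W^Q=0$.
\end{lem}

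\begin{proof}
We go through the cases of Theorem \ref{ShTo}. In case (1), the given reflections
are disjoint transpositions. So $2(r-1)\le r+1$, that is, $r\le3$, and we let $Q$
be generated by a cycle of length $r+1\in\{2,3,4\}$. In case (2), choose a prime
$q$ dividing $m$, and let $Q$ consist of the diagonal matrices of determinant $1$
whose diagonal entries are $q$th roots of unity. In case (3), the root system
$E_6$ contains $A_2\times A_2\times A_2$, and we take the Sylow $3$-subgroup of
the Weyl group of this subsystem. In case (4), we take a group of scalars of
prime order.
\end{proof}

Let $s_i$ be the automorphism of $\C[x_1,\dots,x_n]$ which multiplies $x_i$ by a
fixed primitive $p$th root of unity and fixes the other variables.

\begin{prop}\label{Prop_acyclic}
Let $\Gamma$ be a finite group of $\C$-automorphisms of $\C[x_1,\dots,x_n]$
containing $s_1,\dots,s_n$. Let $f=\gamma(x_j)$ for some $\gamma\in\Gamma$ and
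$j\in[n]$. If $f$ is non-constant on $\A_I$, then its zero scheme in $\A_I$ is
smooth and is $q$-acyclic for some prime $q$.
\end{prop}

\begin{proof}
Put $s=\gamma s_j\gamma^{-1}$, and let $H$ be generated by $s$ and the $s_i$ with
$i\in I$. The fixed scheme of $s$ has ideal $(f)$. So the zero scheme $Y$ of $f$
in $\A_I$ is the fixed scheme of $H$. It is smooth by Theorem \ref{Fixed}, and it
is non-empty of dimension $n-|I|-1$.

Choose a closed point $y\in Y$. The group $H$ acts faithfully on $V=T_y\A^n$, and
we fix an invariant Hermitian inner product. The generators $s$ and $s_i$ act as
reflections. Let $\alpha$ and $\alpha_i$ be normal vectors to their mirrors. These
$|I|+1$ vectors are linearly independent, because $\dim V^H=n-|I|-1$. Two unitary
reflections with distinct mirrors commute exactly when their normal vectors are
orthogonal. In particular, the $\alpha_i$ are pairwise orthogonal.

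Let $J$ be the set of $i\in I$ for which $\alpha_i$ is not orthogonal to $\alpha$.
Let $H'$ be generated by $s$ and the $s_i$ with $i\in J$, and let $W$ be spanned by
$\alpha$ and the $\alpha_i$ with $i\in J$. Then $H'$ acts trivially on $W^\perp$.
It acts irreducibly on $W$: each of the spanning vectors lies in a given
invariant subspace or in its orthogonal complement, and every $\alpha_i$ with
$i\in J$ must lie on the same side as $\alpha$. Moreover, $H'$ contains
$|J|=\dim W-1$ commuting reflections with distinct mirrors. By Lemma
\ref{Lem_elliptic}, there are a prime $q$ and a $q$-subgroup $Q$ of $H'$ with
$W^Q=0$.

The group $H'$ commutes with $s_i$ for $i\in I\setminus J$. It therefore acts on
the affine space $\A':=\A_{I\setminus J}$. By Theorems \ref{Fixed} and
\ref{Smith}, the scheme $(\A')^Q$ is smooth, $q$-acyclic and connected. Since
$V^Q=W^\perp$, its tangent space at $y$ is
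\[
T_y\A'\cap W^\perp=V^H=T_yY.
\]
Thus $Y$ is a closed subscheme of the smooth variety $(\A')^Q$ and has the same
dimension. Hence $Y=(\A')^Q$.
\end{proof}

\begin{thm}\label{Th_over}
Let $k$ be a field of characteristic $0$, and let $\Gamma$ be a finite subgroup of
$\Aut_k(k^{[n]})$ which contains a subgroup $G\cong(\Z/p)^n$. Then $\Gamma$ acts
linearly on any system of variables on which $G$ acts diagonally. In particular,
$\Gamma$ is linearizable.
\end{thm}

\begin{proof}
Such variables $x_1,\dots,x_n$ exist by Theorem \ref{Th_field}. The polynomials
$\gamma(x_j)$ have their coefficients in a finitely generated subfield of $k$,
which embeds in $\C$. So we may assume that $k=\C$. Then $G$ is generated by
$s_1,\dots,s_n$.

Fix $f=\gamma(x_j)$. The integral homology groups of a complex variety are
finitely generated. So a variety which is $q$-acyclic for one prime $q$ is
$\ell$-acyclic for all but finitely many primes $\ell$. There are finitely many
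subsets $I$, so Proposition \ref{Prop_acyclic} provides a prime $\ell$ for which
Lemma \ref{Lem_linear} applies to $f$. Thus $\deg f=1$.

It follows that $\Gamma$ acts on $\A^n$ by affine maps. The barycentre of an orbit
is fixed by $\Gamma$, and the only point fixed by $G$ is the origin. Hence
$\Gamma$ fixes the origin and acts linearly.
\end{proof}

Bia{\l}ynicki-Birula's theorem also covers tori of dimension $n-1$. Our
criterion needs $n$ mirrors, so it leaves the finite analogue of that case
undecided.

\begin{prob}
Is every faithful action of $(\Z/p)^{n-1}$ on $\A^n_\C$ linearizable?
\end{prob}

\end{document}
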